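\documentclass{amsart}
\usepackage{amssymb,amsfonts,url}

\def \K {\mathcal{K}}
\def \X {\mathcal{X}}
\def \Y {\mathcal{Y}}
\def \cO {\mathcal{O}}
\def \cV {\mathcal{V}}
\def \ov {\overline}
\def \mni {\medskip\noindent}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lm}{lm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stably triangulable and tame derivations]
{Stably triangulable and tame locally nilpotent derivations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally nilpotent derivation in dimension three which becomes
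triangulable after adjoining any number of variables is already triangulable.
We also prove that its exponential is tame if and only if it is triangular in a
tame coordinate system. This answers two questions of Freudenburg.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\K$ be a field of characteristic zero and write $\K^{[n]}$ for the
polynomial ring in $n$ variables over $\K$. Algebraic $G_a$-actions on affine
$n$-space correspond, through $\X\mapsto\exp(t\X)$, to locally nilpotent
$\K$-derivations of $\K^{[n]}$. Such a derivation is {\it triangular} in a
coordinate system $x_1,\ldots,x_n$ when $\X(x_i)\in\K[x_1,\ldots,x_{i-1}]$ for
all $i$, and {\it triangulable} when it is triangular in some coordinate system.

\medskip There are two natural ways of weakening this property. We call $\X$
{\it stably triangulable} if, for some $m$, its extension to
$\K^{[n]}[T_1,\ldots,T_m]$ defined by $\X(T_i)=0$ is triangulable. We may also
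require only that $\exp(\X)$ be conjugate to a {\it tame} automorphism, that is,
to a product of affine and triangular automorphisms in the standard variables.

\medskip Non-triangulable derivations were found by Bass \cite{bass} for $n=3$
and by Popov \cite{popov87} for all $n\geq 3$. Popov's obstruction is that the
variety of fixed points of a triangular action is a cylinder. It disappears as
soon as one variable is adjoined, and stabilization is known to remove other
obstructions too. Bass' action contains the Nagata automorphism, which is not
tame \cite{su}, yet the action becomes tame in dimension four \cite{smith}.
Moreover, every unipotent group action is stably triangulable if birational
changes of coordinates are allowed \cite{popov17}.

\medskip This leads to the following questions, raised in Freudenburg's book, see
\cite[Chapters 3 and 11]{freudenburg}. Is every $G_a$-action on affine space
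stably triangulable? Is every tame $G_a$-action on affine $3$-space triangulable?
Concerning the first one, it is shown in \cite[Chapter 3]{freudenburg} that one
extra variable does not suffice for Bass' action. The second one was answered
positively by Kuroda \cite{kuroda_wild} for derivations which kill a tame
coordinate. He also proved that the exponentials of several families of rank
three derivations are not tame.

\medskip Our purpose is to settle both questions. We show that, for a locally
nilpotent derivation $\X$ of $\K[x,y,z]$, {\it being triangulable, being stably
triangulable and having an exponential conjugate to a tame automorphism are
equivalent properties}. Thus every non-triangulable action in dimension three is
a counterexample to the first question, and the answer to the second one is yes.

\medskip The method for the stable question comes from the work of Barkatou,
El Houari and El Kahoui \cite{bee}, who decide triangulability in dimension
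three. They read the first variable of a triangular form from a generator of the
plinth ideal. They find the second one from the relation which ties a minimal
local slice to the ring of constants modulo each prime factor of that generator,
and then apply the theorem on residual coordinates. We show that the same data
can be controlled in the presence of extra variables. The new point is that a
triangular form in any dimension forces a congruence between two univariate
derivatives, and that this congruence is enough to triangulate in dimension
three. There is no general cancellation principle behind this: stably conjugate
derivations in dimension three need not be conjugate, and the result fails in
dimension five. The tame question is handled differently. We deduce the answer
from the reduction theory of Shestakov, Umirbaev and Kuroda and from a theorem of
Lamy and Przytycki \cite{lp}, by adapting the fixed point argument with which the
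latter authors linearize finite tame groups.

\medskip Section \ref{sec:basics} collects the known results we need. In section
\ref{sec:rank} we reduce the stable question to derivations of rank two. Section
\ref{sec:criterion} gives the triangulability criterion, and section
\ref{sec:stable} shows that stably triangulable derivations satisfy it. Tame
exponentials are studied in section \ref{sec:tame}, and the last section is
devoted to examples.

\section{Notation and basic facts}\label{sec:basics}

All fields have characteristic zero. We put $B=\K[x,y,z]$ and
$B[T]=B[T_1,\ldots,T_m]$, where $m\geq 0$. A derivation of $B$ is always extended
to $B[T]$ by sending the $T_i$'s to zero. A subring $C$ of a domain is {\it
factorially closed} if it contains all the factors of its nonzero elements. A
domain $C$ is factorially closed and algebraically closed in any polynomial ring
over $C$.

\subsection{Coordinates}
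A {\it coordinate system} of $\K^{[n]}$ is a list of $n$ generators of this
$\K$-algebra, and a {\it coordinate} is a member of such a list. The next
statement gathers three classical results, due respectively to Abhyankar and Moh
\cite{am}, to Kaliman \cite{kaliman02} (see \cite{dk} for arbitrary fields), and
to Bhatwadekar and Dutta \cite{bd}.

\begin{theorem}\label{coordinates}
i) Let $\kappa$ be a field and $P,S\in\kappa[t]$ be nonconstant with
$\kappa[P,S]=\kappa[t]$. Then one of $\deg P$, $\deg S$ divides the other.

ii) Let $u\in B$ be nonconstant and such that $\K(u)\otimes_{\K[u]}B$ is a
polynomial ring in two variables over $\K(u)$. Then $u$ is a coordinate of $B$.

iii) Let $v\in\K[u][y,z]$ be a coordinate over the residue field of every prime
ideal of $\K[u]$. Then $\K[u][y,z]=\K[u][v,w]$ for some $w$.
\end{theorem}

\subsection{Locally nilpotent derivations}
We refer to \cite{freudenburg} for the following facts. The kernel of a locally
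nilpotent derivation $\X$ of a domain containing $\mathbb{Q}$ is factorially
closed. If $\X$ has a {\it slice}, that is, an element $s$ with $\X(s)=1$, then
the domain is the polynomial ring in $s$ over the kernel. A derivation is {\it
irreducible} if its image lies in no proper principal ideal. Every nonzero
locally nilpotent derivation of $\K^{[n]}$ can be written $\X=a\Y$, where $\Y$ is
irreducible and locally nilpotent and $\Y(a)=0$. The {\it rank} of $\X$ is $n-r$,
where $r$ is the largest number of members of a coordinate system killed by $\X$.

\begin{theorem}[Rentschler \cite{rentschler}]\label{rentschler}
Let $\kappa$ be a field and $\X$ be a nonzero locally nilpotent derivation of
$\kappa^{[2]}$. Then $\X=h(f_1)\partial_{f_2}$ for some coordinate system
$f_1,f_2$ and some univariate polynomial $h$. In particular its kernel is
$\kappa[f_1]$.
\end{theorem}

\subsection{The plinth ideal}
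Let $\Y$ be a locally nilpotent derivation of $B$ with kernel $A$. Its {\it
plinth ideal} is the ideal $A\cap\Y(B)$ of $A$.

\begin{theorem}\label{dimension_three}
Let $\Y$ be an irreducible locally nilpotent derivation of $B$ with kernel $A$.
Then the following hold:

i) $A=\K[f,g]$ is a polynomial ring in two variables,

ii) the plinth ideal of $\Y$ is principal,

iii) if $\Y(B)$ generates the unit ideal of $B$ then $\Y$ has a slice,

iv) if $u,v,w$ is a coordinate system of $B$ and $A=\K[u,p]$, then
$\Y=\mu(\partial_vp\,\partial_w-\partial_wp\,\partial_v)$ with $\mu\in\K^{\star}$.
\end{theorem}

\mni Part $i)$ is Miyanishi's Theorem \cite{miyanishi}. Parts $ii)$ and $iii)$
come from theorems of Bonnet \cite{bonnet} and Kaliman \cite{kaliman04}; see
\cite{dk} for these three statements over an arbitrary field of characteristic
zero. Part $iv)$ is in \cite{df}.

\medskip Until the end of section \ref{sec:stable} we fix a nonzero locally
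nilpotent derivation $\X=a\Y$ of $B$, with $\Y$ irreducible. We denote by $A$ its
kernel, by $c$ a generator of the plinth ideal of $\Y$, and by $s$ an element of
$B$ such that $\Y(s)=c$. In the terminology of \cite{bee}, $s$ is a {\it minimal
local slice}. Since $\Y$ acts on $B[T]$ coefficient by coefficient, its extension
is irreducible, with kernel $A[T]$ and plinth ideal $cA[T]$. If $c\in\K^{\star}$
then $B=\K[f,g,s]$ and $\X=ac\,\partial_s$ is triangular and of rank one.

\section{Reduction to rank two}\label{sec:rank}

It is shown in \cite[section 3]{bee} that $\Y$ has rank two when $c$ is a
nonconstant polynomial in a coordinate of $A$. The following Lemma allows us to
detect this situation in $B[T]$.

\begin{lemma}\label{first_variable}
Assume that $c\notin\K$. Let $x_1,\ldots,x_n$ be a coordinate system of $B[T]$
and assume that $C=\K[x_1,\ldots,x_r]$ satisfies $c\in C\subset A[T]$. Then there
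exist a coordinate $u$ of $B$ and a polynomial $p$ such that $A=\K[u,p]$ and
$A\cap C=\K[u]$.
\end{lemma}
\begin{proof}
We first show that $A\not\subset C$. Otherwise we have morphisms of affine spaces
$$\Spec B[T]\stackrel{\alpha}{\longrightarrow}\Spec A[T]
\stackrel{\beta}{\longrightarrow}\Spec C
\stackrel{\gamma}{\longrightarrow}\Spec A,$$
which we consider over an algebraic closure of $\K$. Both $\beta\alpha$ and
$\gamma\beta$ are coordinate projections. Hence $\beta$ is onto, and the
differential of $\gamma$ is onto at every point. The same is then true for the
differential of $\gamma\beta\alpha$. This means that the $2\times 2$ minors of the
Jacobian matrix of $f,g$ generate the unit ideal of $B$. The derivation
$\jac_{(x,y,z)}(f,g,\cdot)$ is therefore irreducible. It is proportional to $\Y$
over $\Frac B$, as both kill $f$ and $g$, so the two differ by a factor in
$\K^{\star}$. By Theorem \ref{dimension_three} $iii)$, $\Y$ has a slice, which
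contradicts $c\notin\K$.

\medskip The ring $A_0=A\cap C$ is factorially closed and algebraically closed in
$A$. It contains $c$ and differs from $A$, so it has transcendence degree one
over $\K$. Let $L=\Frac A_0$ and $A_L=L\otimes_{A_0}A$. The $L$-algebra $A_L$ is
finitely generated, regular and of dimension one. As $A_L$ is normal, $L$ is
algebraically closed in $\Frac A$. Thus $\Gamma=\Spec A_L$ is a smooth
geometrically integral affine curve over $L$.

\mni The image of $A_L$ in $(\Frac C)[x_{r+1},\ldots,x_n]$ is not contained in
$\Frac C$. So, over an algebraic closure of $\Frac C$, the curve $\Gamma$ receives
a nonconstant morphism from an affine space, and it is consequently an affine
line. The affine line has no nontrivial forms in characteristic zero, whence
$A_L=L[p_0]$ for some $p_0$. A multiple of $d/dp_0$ by a suitable nonzero element
of $A_0$ is a locally nilpotent derivation of $A$, with kernel $A\cap L=A_0$.
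Theorem \ref{rentschler} now gives $A_0=\K[u]$ and $A=\K[u,p]$.

\mni Finally $c\in\K[u]$, so $s/c$ is a slice of $\Y$ in $\K(u)\otimes_{\K[u]}B$.
This ring is thus $\K(u)[p,s]$, and Theorem \ref{coordinates} $ii)$ shows that
$u$ is a coordinate of $B$.
\end{proof}

\begin{theorem}\label{reduction}
Assume that $c\notin\K$ and that $\X$ is triangular in a coordinate system
$x_1,\ldots,x_n$ of $B[T]$. Let $x_{r+1}$ be the first variable not killed by
$\X$, and $C=\K[x_1,\ldots,x_r]$. Then the following hold:

i) $\Y$ is triangular in $x_1,\ldots,x_n$,

ii) $A=\K[u,p]$, where $u$ is a coordinate of $B$ which belongs to $C$,

iii) $a$ and $c$ belong to $\K[u]$.
\end{theorem}
\begin{proof}
We have $a\Y(x_i)\in\K[x_1,\ldots,x_{i-1}]$ and this ring is factorially closed
in $B[T]$, which gives $i)$. For $i=r+1$ the product is nonzero, so $a$ and
$\Y(x_{r+1})$ both lie in $C$. Since $C\subset A[T]$, the element $\Y(x_{r+1})$
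belongs to the plinth ideal $cA[T]$. Hence $c$ divides a nonzero element of $C$,
and $c\in C$. Lemma \ref{first_variable} gives $ii)$, and also $iii)$ because
$a,c\in A\cap C$.
\end{proof}

\begin{corollary}\label{stable_rank}
A locally nilpotent derivation of $B$ and its extension to $B[T]$ have the same
rank.
\end{corollary}
\begin{proof}
The rank cannot increase under extension, and $\X$ has rank one if
$c\in\K^{\star}$. So assume that $c\notin\K$. If the extension had rank one then
$\Y$, being irreducible, would have a slice in $B[T]$, which is impossible. If it
has rank two, then $B[T]=C[x_{n-1},x_n]$ with
$C=\K[x_1,\ldots,x_{n-2}]\subset A[T]$. The derivation $\Y$ stays irreducible over
$\Frac C$, where it has a slice by Theorem \ref{rentschler}. Thus $cA[T]$ contains
a nonzero element of $C$. It follows that $c\in C$, and Lemma
\ref{first_variable} shows that $\X$ kills a coordinate of $B$.
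\end{proof}

\section{A differential criterion for triangulability}\label{sec:criterion}

In this section we assume that
\begin{equation}\label{rank_two}
A=\K[u,p],\qquad u \mbox{ is a coordinate of } B,\qquad c\in\K[u]\setminus\K .
\end{equation}
The ring $\K[u]$ is then the algebraic closure of $\K[c]$ in $B$, so it depends
only on $\Y$. Let $\pi\in\K[u]$ be a prime factor of $c$, and put
$\cO=\K[u]_{(\pi)}$ and $\kappa=\cO/\pi$. A bar denotes reduction modulo $\pi$.

\medskip Since $\Y$ is irreducible, $\ov{\Y}$ is a nonzero locally nilpotent
derivation of $\ov{B}=\kappa^{[2]}$. By Theorem \ref{rentschler} we may write
$\ov{B}=\kappa[\vartheta,\eta]$, where $\kappa[\vartheta]$ is the kernel of
$\ov{\Y}$. Both $\ov{p}$ and $\ov{s}$ lie in this kernel, say
$$\ov{p}=P(\vartheta),\qquad \ov{s}=S(\vartheta).$$
Automorphisms of $\kappa^{[2]}$ are tame \cite{jung,kulk}, and so they lift to
$\cO^{[2]}$. We may therefore write $\cO\otimes_{\K[u]}B=\cO[y_1,y_2]$ with
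$\ov{y}_1=\vartheta$ and $\ov{y}_2=\eta$. Let $\partial_1,\partial_2$ be the
corresponding partial derivatives. By Theorem \ref{dimension_three} $iv)$ there
is a unit $\varepsilon$ of $\cO$ such that
\begin{equation}\label{jacobian}
\Y=\varepsilon\,(\partial_1p\,\partial_2-\partial_2p\,\partial_1),\qquad
\ov{\Y}=\ov{\varepsilon}\,P'(\vartheta)\,\partial_{\eta}.
\end{equation}
In particular $P$ is nonconstant. The condition we are interested in is
\begin{equation}\tag{$*_{\pi}$}
S' \mbox{ is congruent modulo } P' \mbox{ to an element of } \kappa .
\end{equation}

\mni Part $ii)$ of the next Lemma is a property of degenerating plane
automorphisms, of the kind studied by Sathaye in \cite{sathaye}. We give a direct
proof.

\begin{lemma}\label{line}
With the above notation the following hold:

i) $S\notin\kappa[P]$, and in particular $\deg P\geq 2$,

ii) $\kappa[P,S]$ is a polynomial ring in one variable over $\kappa$.
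\end{lemma}
\begin{proof}
$i)$ If $S\in\kappa[P]$ then $s-\ell(u,p)=\pi s_1$ for some polynomial $\ell$ and
some $s_1\in B$. Then $c/\pi=\Y(s_1)$ lies in the plinth ideal $cA$, which is
absurd.

\medskip $ii)$ Consider $B_0=\cO[p,s]\subset B_1=\cO[y_1,y_2]$. These are
polynomial rings in two variables over $\cO$, and they coincide after inverting
$\pi$, since $s/c$ is then a slice. The induced map $B_0/\pi B_0\to B_1/\pi B_1$
has image $\kappa[P(\vartheta),S(\vartheta)]$, which has dimension one. Its kernel
is therefore generated by an irreducible polynomial $h$. This map is not onto, so
$B_0\neq B_1$ and $y_i\notin B_0$ for some $i$. Let $j$ be the other index.

\mni Let $d\geq 1$ be minimal such that $q=\pi^dy_i\in B_0$. The class of $q$ in
$B_0/\pi B_0$ is nonzero, and it is a multiple of $h$ because $q\in\pi B_1$. Let
$e\in\mathbb{Z}$ be minimal such that $\pi^e\partial_j$ maps $B_0$ to itself. This
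derivation kills $q$ and induces a nonzero locally nilpotent derivation of
$B_0/\pi B_0$. The kernel of the latter is factorially closed, so it contains $h$.
By Theorem \ref{rentschler} we have $B_0/\pi B_0=\kappa[f_1,f_2]$ with
$h\in\kappa[f_1]$. The field $\kappa[f_1]/(h)$ embeds over $\kappa$ in
$\kappa[\vartheta]$, so it equals $\kappa$. Hence $\kappa[P,S]\simeq\kappa[f_2]$.
\end{proof}

\begin{lemma}\label{linear}
If $(*_{\pi})$ holds then $S(\vartheta)=\lambda\vartheta+\ell_{\pi}(P(\vartheta))$,
where $\lambda\in\kappa^{\star}$ and $\ell_{\pi}$ is a polynomial over $\kappa$.
\end{lemma}
\begin{proof}
Choose $S_0\in S+\kappa[P]$ of minimal degree. It is nonconstant by Lemma
\ref{line} $i)$, and $\deg P$ does not divide $\deg S_0$ by minimality. By Lemma
\ref{line} $ii)$ we have $\kappa[P,S_0]=\kappa[t]$ for some polynomial $t$. Degrees
in $t$ and in $\vartheta$ are proportional, so Theorem \ref{coordinates} $i)$
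shows that $\deg S_0$ divides $\deg P$. Therefore $\deg S_0'<\deg P'$. On the
other hand $S_0'\equiv S'$ modulo $P'$. Condition $(*_{\pi})$ thus forces $S_0'$
to be a constant, and $S_0$ has degree one.
\end{proof}

\mni The passage from the primes $\pi$ to $B$ is done as in
\cite[section 5]{bee}, by Chinese remaindering and residual coordinates.

\begin{theorem}\label{criterion}
Assume that (\ref{rank_two}) holds and that $(*_{\pi})$ holds for every prime
factor $\pi$ of $c$. Then there is a coordinate system $u,v,w$ of $B$ such that
$$\Y(u)=0,\qquad \Y(v)=c(u),\qquad \Y(w)\in\K[u,v].$$
\end{theorem}
\begin{proof}
Choose $\ell\in\K[u][p]$ whose reduction modulo each prime factor $\pi$ of $c$ is
the polynomial $\ell_{\pi}$ of Lemma \ref{linear}, and put $v=s-\ell$. Then
$\Y(v)=c$. Modulo such a $\pi$ we have $\ov{v}=\lambda\vartheta$, which is a
coordinate. Over the residue field of any other prime ideal of $\K[u]$, the zero
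ideal included, $v/c$ is a slice of the induced derivation. The kernel of this
derivation is a polynomial ring in one variable by Theorem \ref{rentschler}, so
$v$ is again a coordinate. Theorem \ref{coordinates} $iii)$ gives $B=\K[u,v,w]$.

\mni By Theorem \ref{dimension_three} $iv)$ we have $c(u)=\Y(v)=-\mu\,\partial_wp$.
Hence $\mu p=Q(u,v)-c(u)w$ for some polynomial $Q$, and
$\Y(w)=\mu\,\partial_vp=\partial_vQ(u,v)$.
\end{proof}

\section{Removing the extra variables}\label{sec:stable}

A triangular derivation lowers leading monomials for the lexicographic order. We
combine this with the following consequence of (\ref{jacobian}): for all
$F,G\in\cO[y_1,y_2,T]$,
\begin{equation}\label{congruence}
\Y(F)\,\partial_1G\equiv\Y(G)\,\partial_1F \pmod{\partial_1p}.
\end{equation}
The prime $\pi$ does not divide $\partial_1p$, whose reduction is $P'(\vartheta)$.
So a common factor $\pi$ may be cancelled in any congruence modulo $\partial_1p$.

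\begin{lemma}\label{key}
Assume that $c\notin\K$ and that $\X$ is triangular in a coordinate system
$x_1,\ldots,x_n$ of $B[T]$. Then (\ref{rank_two}) holds, and $(*_{\pi})$ holds for
every prime factor $\pi$ of $c$.
\end{lemma}
\begin{proof}
Let $r$ and $C$ be as in Theorem \ref{reduction}. That Theorem gives
(\ref{rank_two}), and shows that $\Y$ is triangular in $x_1,\ldots,x_n$ and that
$u\in C$. Fix $\pi$ and keep the notation of section \ref{sec:criterion}. Since
$\pi\in C$, the ring $R=B[T]/\pi B[T]$ has two descriptions as a polynomial ring,
$$R=\kappa[\vartheta,\eta,T]=\ov{C}[x_{r+1},\ldots,x_n],\qquad \ov{C}=C/\pi C .$$
In particular $\ov{C}$ is a domain containing $\kappa$. The image of $A[T]$ in $R$
is $\kappa[P(\vartheta),T]$, and $\deg P\geq 2$ by Lemma \ref{line}. Hence
\begin{equation}\label{not_constant}
\vartheta \mbox{ is not the class of an element of } A[T].
\end{equation}

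\medskip We begin by choosing a lift of $\vartheta$. Let $j$ be minimal such that
$\Y(x_j)\notin\pi B[T]$. It exists since $\Y$ is irreducible, and $j>r$. Put
$E=C[x_{r+1},\ldots,x_{j-1}]$. This ring is stable under $\Y$, and its image
$\ov{E}$ in $R$ is killed by $\ov{\Y}$. So
$\ov{E}\subset\kappa[\vartheta,T]$. The class of $\Y(x_j)$ is a nonzero element of
$\ov{E}$, and by (\ref{jacobian}) it is a multiple of $P'(\vartheta)$. As $R$ is a
polynomial ring over $\ov{E}$, we get $P'(\vartheta)\in\ov{E}$. Since $P'$ is
nonconstant, this gives $\vartheta\in\ov{E}$.

\mni Order the monomials in $x_{r+1},\ldots,x_n$ lexicographically, with
$x_{r+1}\prec\cdots\prec x_n$, and write $\lm$ for the leading monomial of a
nonzero polynomial with coefficients in $C$ or in $\ov{C}$. The derivation $\Y$ is
$C$-linear and triangular, so $\lm(\Y(F))\prec\lm(F)$ whenever $\Y(F)\neq 0$. Let
$M=\lm(\vartheta)$. We have $M\neq 1$ by (\ref{not_constant}). Lifting the nonzero
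coefficients of $\vartheta$ to $C$, we obtain $\theta\in E$ with
$\ov{\theta}=\vartheta$ and $\lm(\theta)=M$. By (\ref{not_constant}) again,
$\Y(\theta)\neq 0$. Let us write
$$\Y(\theta)=\pi^{e}q,\qquad q\in E,\quad \ov{q}\neq 0 .$$
Then $\ov{q}\in\kappa[\vartheta,T]$ and $\lm(\ov{q})\prec M$.

\medskip We claim that $\ov{q}\in\kappa^{\star}$. Let $\theta_0,q_0\in B$ be
obtained from $\theta,q$ by setting $T=0$. We have $\Y(\theta_0)=\pi^eq_0$,
$\ov{\theta}_0=\vartheta$ and $\ov{q}_0\in\kappa[\vartheta]$. Apply
(\ref{congruence}) to $\theta$ and $\theta_0$ and cancel $\pi^e$. This gives
$$q\,\partial_1\theta_0\equiv q_0\,\partial_1\theta \pmod{\partial_1p}.$$
Both $\partial_1\theta$ and $\partial_1\theta_0$ reduce to $1$ modulo $\pi$, so
$P'(\vartheta)$ divides $\ov{q}-\ov{q}_0$ in $R$. Let $d=\deg P'\geq 1$ and let
$\rho(\vartheta)$ be the remainder of $\ov{q}_0$ on division by $P'(\vartheta)$.
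Then $\ov{q}-\rho(\vartheta)$ is a multiple of $P'(\vartheta)$, whose leading
monomial is $M^d$. But all the monomials of $\ov{q}$ and of $\rho(\vartheta)$ are
smaller than $M^d$. Since $\ov{C}$ is a domain, we must have
$\ov{q}=\rho(\vartheta)$. The inequality $\lm(\ov{q})\prec M$ now shows that $\rho$
is constant, and the claim is proved.

\medskip Finally, apply (\ref{congruence}) to $\theta$ and $s$. If $c=\pi^kc_1$,
with $c_1$ a unit of $\cO$, we get
$$\pi^eq\,\partial_1s\equiv\pi^kc_1\,\partial_1\theta \pmod{\partial_1p}.$$
If $k<e$, cancelling $\pi^k$ and reducing modulo $\pi$ shows that $P'(\vartheta)$
divides the unit $\ov{c}_1$, which is impossible. So $k\geq e$. Cancelling
$\pi^e$ and reducing, we find that $\ov{q}\,S'(\vartheta)$ is congruent modulo
$P'(\vartheta)$ to the class of $\pi^{k-e}c_1$, which lies in $\kappa$. As
$\ov{q}\in\kappa^{\star}$, this is $(*_{\pi})$.
\end{proof}

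\mni We arrive at the first of our two main results.

\begin{theorem}\label{main}
Let $\X=a\Y$ be a nonzero locally nilpotent derivation of $\K[x,y,z]$, with $\Y$
irreducible, and let $c$ generate the plinth ideal of $\Y$. Then the following are
equivalent:

i) $\X$ is triangulable,

ii) $\X$ is stably triangulable,

iii) either $c\in\K^{\star}$, or else (\ref{rank_two}) holds, $a\in\K[u]$ and
$(*_{\pi})$ holds for every prime factor $\pi$ of $c$.
\end{theorem}
\begin{proof}
The implication $i)\Rightarrow ii)$ is trivial, and $ii)\Rightarrow iii)$ follows
from Theorem \ref{reduction} and Lemma \ref{key}.

\mni $iii)\Rightarrow i)$ The case $c\in\K^{\star}$ was dealt with at the end of
section \ref{sec:basics}. In the other case $\X=a(u)\Y$ is triangular in the
coordinate system $u,v,w$ given by Theorem \ref{criterion}.
\end{proof}

\begin{remark}\label{five}
The equivalence of $i)$ and $ii)$ fails in dimension five. By \cite{openai} there
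is a $\mathbb{C}$-algebra $D$ such that $D[w]\simeq\mathbb{C}^{[5]}$ and
$D\not\simeq\mathbb{C}^{[4]}$. Let $a$ be the product of a finite set of nonzero
generators of $D$, and $\X=a\,\partial_w$. Since $D[T_1]$ is a polynomial ring,
$\X$ is stably triangulable. Suppose it is triangular in a coordinate system of
$D[w]$, and define $r$ and $C$ as in Theorem \ref{reduction}. Then $a$ divides the
nonzero element $\X(x_{r+1})$ of $C$, so $D\subset C\subset\ker\X=D$. Thus $D$ is a
polynomial ring, a contradiction. We do not know what happens in dimension four.
\end{remark}

\section{Derivations with a tame exponential}\label{sec:tame}

A coordinate system of $B$ is {\it tame} if it is the image of $x,y,z$ under a
tame automorphism. The {\it degree} of an automorphism is the largest degree of
the images of $x,y,z$. An automorphism is {\it elementary} if it adds to one of
the variables a polynomial in the other two and fixes these two. We use the
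reduction theorem of Shestakov and Umirbaev \cite{su} in the form given by Kuroda
\cite{kuroda_su}, and we only need the following part of it.

\begin{theorem}\label{su_theorem}
Let $f_1,f_2,f_3$ be a tame coordinate system of $B$ with $\sum\deg f_i>3$. After
permuting the $f_i$'s, there exist $\alpha,\beta,\gamma\in\K$ and a polynomial $H$
in two variables such that
$$g_1=f_1+\alpha f_3^2+\beta f_3,\qquad g_2=f_2+\gamma f_3,\qquad
g_3=f_3+H(g_1,g_2)$$
satisfy $\sum\deg g_i<\sum\deg f_i$.
\end{theorem}

\medskip A tame coordinate system, together with positive real weights for its
three members, defines a weighted degree function on $B$. Let $\cV$ be the set of
all these functions, taken up to a positive factor. A tame automorphism $\sigma$
acts on $\cV$ by $\delta\mapsto\delta\circ\sigma^{-1}$. The following is the main
result of \cite{lp}, where it is stated in terms of the valuations $-\delta$.

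\begin{theorem}[Lamy--Przytycki]\label{lp_theorem}
The set $\cV$ carries a complete {\rm CAT(0)} metric for which the tame group acts
by isometries.
\end{theorem}

\begin{lemma}\label{bounded}
A group of tame automorphisms of $B$ whose degrees are bounded fixes a point of
$\cV$.
\end{lemma}
\begin{proof}
Let $o\in\cV$ be the class of the usual degree, and let $|\sigma|$ be the distance
from $o$ to $\sigma o$. We have $|\sigma\tau|\leq|\sigma|+|\tau|$ and
$|\sigma^{-1}|=|\sigma|$, and $|\sigma|=0$ if $\sigma$ is affine. An elementary
automorphism $\tau$ of degree at most $e$ fixes the class of the degree function
which gives weight $e$ to the modified variable and weight $1$ to the other two.
So $|\tau|$ is at most twice the distance from $o$ to one of three points which
depend only on $e$.

\mni We show by induction on $d$ that $|\sigma|$ is bounded on the set of tame
automorphisms $\sigma=(f_1,f_2,f_3)$ with $\sum\deg f_i\leq d$. If this sum is $3$
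then $\sigma$ is affine. Otherwise apply Theorem \ref{su_theorem}, and put
$\sigma_1=(g_1,g_2,f_3)$ and $\sigma_2=(g_1,g_2,g_3)$. The automorphism
$\sigma^{-1}\sigma_1$ is a product of affine automorphisms and of one elementary
automorphism of degree at most $2$. The automorphism $\sigma_1^{-1}\sigma_2$ is
elementary. Its degree is at most $4d^3$, because $\deg\sigma_1\leq 2d$ and
$\deg\sigma_1^{-1}\leq(\deg\sigma_1)^2$, see \cite{bcw}. Hence
$|\sigma^{-1}\sigma_2|$ is bounded in terms of $d$. So is $|\sigma_2|$ by
induction, and therefore so is $|\sigma|$.

\mni The given group thus has a bounded orbit in $\cV$. A group of isometries of a
complete CAT(0) space with a bounded orbit has a fixed point
\cite[Corollary II.2.8]{bh}.
\end{proof}

\mni Our second main result is the following.

\begin{theorem}\label{tame}
Let $\X$ be a locally nilpotent derivation of $\K[x,y,z]$. Then the following are
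equivalent:

i) $\exp(\X)$ is tame,

ii) $\exp(t\X)$ is tame for every $t\in\K$,

iii) $\X$ is triangular in a tame coordinate system.
\end{theorem}
\begin{proof}
The implications $iii)\Rightarrow ii)\Rightarrow i)$ are clear.

\mni $i)\Rightarrow iii)$ Let $\sigma=\exp(\X)$. For $h\in B$, the polynomials
$\sigma^k(h)$, $k\in\mathbb{Z}$, all lie in the finite dimensional space spanned by
the $\X^i(h)$. By Lemma \ref{bounded} there are a tame coordinate system
$f_1,f_2,f_3$ and weights $\omega_1,\omega_2,\omega_3>0$ whose degree function
$\delta$ satisfies $\delta\circ\sigma=\lambda\delta$ with $\lambda>0$. The numbers
$\delta(\sigma^k(f_1))=\lambda^k\omega_1$, $k\in\mathbb{Z}$, are bounded, so
$\lambda=1$. Each space $V_{\omega}=\{h\;;\;\delta(h)\leq\omega\}$ is thus stable
under $\sigma$. It is also stable under
$$\X=\sum_{k\geq 1}\frac{(-1)^{k-1}}{k}(\sigma-1)^k,$$
the sum being finite on every polynomial.

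\mni Let $\omega$ be one of the three weights. Let $B_{\omega}$ be the algebra
generated by the $f_i$'s of weight less than $\omega$, and $W_{\omega}$ the vector
space spanned by those of weight $\omega$. If $\omega_i<\omega$ then
$\X(f_i)\in V_{\omega_i}\subset B_{\omega}$, so $B_{\omega}$ is stable under $\X$.
Moreover $V_{\omega}=W_{\omega}\oplus(V_{\omega}\cap B_{\omega})$. Hence $\X$
induces a nilpotent endomorphism of
$V_{\omega}/(V_{\omega}\cap B_{\omega})\simeq W_{\omega}$. Choose a basis of
$W_{\omega}$ in which this endomorphism sends each vector into the span of the
preceding ones, and list these bases by increasing $\omega$. The result is a
coordinate system in which $\X$ is triangular. It is tame, since it is obtained
from $f_1,f_2,f_3$ by a linear change.
\end{proof}

\begin{corollary}\label{conjugate}
The conditions of Theorem \ref{main} hold if and only if $\exp(\X)$ is conjugate
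to a tame automorphism. In particular, if $\X$ has rank three then $\X$ is not
stably triangulable and no conjugate of $\exp(\X)$ is tame.
\end{corollary}
\begin{proof}
Apply Theorem \ref{tame} to the conjugates of $\X$. For the last assertion, note
that condition $iii)$ of Theorem \ref{main} implies that $\X$ kills a coordinate.
\end{proof}

\mni The triangulability algorithm of \cite{bee} therefore also decides stable
triangulability, and conjugacy of the exponential to a tame automorphism.

\section{Examples}\label{sec:examples}

The first two examples show the two ways in which a rank two derivation can fail
to be stably triangulable. The third one shows that the extra variables cannot be
removed from an arbitrary conjugacy.

\begin{example}
Let $\Y=x\partial_y+2y\partial_z$ and $a=xz-y^2$, so that $\X=a\Y$ is Bass'
derivation. Here $c=x$ and $\K[u]=\K[x]$. Since $a\notin\K[x]$, the derivation $\X$
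is not stably triangulable. On the other hand, let $\tau_t$ be the
$B$-automorphism of $B[T_1]$ which sends $T_1$ to $T_1+ta$. Smith's identity
\cite{smith}
$$\exp(t\X)=\tau_t\exp(T_1\Y)\,\tau_t^{-1}\exp(-T_1\Y)$$
shows that the extended action is tame in every dimension $n\geq 4$. Together with
Theorems \ref{rentschler} and \ref{tame}, this shows that all tame $G_a$-actions on
affine $n$-space are triangulable if and only if $n\leq 3$.
\end{example}

\begin{example}
The following irreducible derivation is due to Daigle \cite{daigle}, and is also
treated in \cite{bee}. Let
$$s=xz+y^2,\qquad p=y+\frac{s^2}{4},\qquad
\Y=\partial_yp\,\partial_z-\partial_zp\,\partial_y .$$
Its kernel is $\K[x,p]$, and $c=\Y(s)=x$. Modulo $x$ we may take $\vartheta=y$,
which gives $P'=1+y^3$ and $S'=2y$. Condition $(*_x)$ fails. So $\Y$ stays
non-triangulable whatever the number of variables adjoined, and $\exp(\Y)$ has no
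tame conjugate in dimension three.
\end{example}

\begin{example}
We adapt a construction used by Moser-Jauslin and Poloni \cite{mjp} for stably
equivalent polynomials. Let $Q_1=3y^2-2y^3$, $Q_2=Q_1+xQ_1^2$ and
$$\Y_i=x^2\partial_y+\partial_yQ_i\,\partial_z,\qquad p_i=Q_i-x^2z .$$
The kernel of $\Y_i$ is $\K[x,p_i]$. With one extra variable $T$, put
$$\tilde p=p_1+xp_1^2+x^2T,\qquad
\tilde T=\frac{\tilde p-x\tilde p^{\,2}-p_1}{x^2},\qquad
\tilde z=\frac{Q_2-\tilde p}{x^2}.$$
The maps $t\mapsto t+xt^2$ and $t\mapsto t-xt^2$ are inverse to each other modulo
$x^2$. It follows that $\tilde T$ and $\tilde z$ are polynomials, that
$\K[x,p_1,T]=\K[x,\tilde p,\tilde T]$, and that the ideals $(x^2,Q_1-p_1)$ and
$(x^2,Q_2-\tilde p)$ of $\K[x,p_1,T,y]$ are equal. Hence $x,y,\tilde z,\tilde T$ is
a coordinate system of $B[T]$. We have $\Y_1(\tilde z)=\partial_yQ_2$ and
$\Y_1(\tilde T)=0$, so $\Y_1$ and $\Y_2$ are conjugate in $B[T]$.

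\mni They are not conjugate in $B$. Indeed, the images of both derivations
generate the ideal $I=(x^2,y(1-y))$, and the radical of the trace of $I$ on either
kernel is generated by $x$. A conjugating automorphism would thus preserve $I$,
send $x$ to $\lambda x$, and send $p_1$ to $\mu p_2+\nu(x)$, with
$\lambda,\mu\in\K^{\star}$. Now $B/I$ is the product of two copies of
$(\K[x]/x^2)[z]$. The two components of $p_1$ are $0$ and $1$, while those of $p_2$
are $0$ and $1+x$. Taking differences we would get $\mu(1+x)=\pm 1$ in $\K[x]/x^2$,
which is false.
\end{example}

\begin{thebibliography}{99}

\bibitem{am}
S. S. Abhyankar and T. T. Moh, \emph{Embeddings of the line in the plane},
J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem{bee}
M. A. Barkatou, H. El Houari and M. El Kahoui, \emph{Triangulable locally
nilpotent derivations in dimension three}, J. Pure Appl. Algebra \textbf{212}
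(2008), 2129--2139.

\bibitem{bass}
H. Bass, \emph{A non-triangular action of $G_a$ on $\mathbb{A}^3$}, J. Pure Appl.
Algebra \textbf{33} (1984), 1--5.

\bibitem{bcw}
H. Bass, E. H. Connell and D. Wright, \emph{The Jacobian conjecture: reduction of
degree and formal expansion of the inverse}, Bull. Amer. Math. Soc. \textbf{7}
(1982), 287--330.

\bibitem{bd}
S. M. Bhatwadekar and A. K. Dutta, \emph{On residual variables and stably
polynomial algebras}, Comm. Algebra \textbf{21} (1993), 635--645.

\bibitem{bonnet}
P. Bonnet, \emph{Surjectivity of quotient maps for algebraic
$(\mathbb{C},+)$-actions and polynomial maps with contractible fibres},
Transform. Groups \textbf{7} (2002), 3--14.

\bibitem{bh}
M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss., vol. 319, Springer, 1999.

\bibitem{daigle}
D. Daigle, \emph{A necessary and sufficient condition for triangulability of
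derivations of $k[X,Y,Z]$}, J. Pure Appl. Algebra \textbf{113} (1996), 297--305.

\bibitem{df}
D. Daigle and G. Freudenburg, \emph{Locally nilpotent derivations over a UFD and
an application to rank two locally nilpotent derivations of $k[X_1,\ldots,X_n]$},
J. Algebra \textbf{204} (1998), 353--371.

\bibitem{dk}
D. Daigle and S. Kaliman, \emph{A note on locally nilpotent derivations and
variables of $k[X,Y,Z]$}, Canad. Math. Bull. \textbf{52} (2009), 535--543.

\bibitem{freudenburg}
G. Freudenburg, \emph{Algebraic theory of locally nilpotent derivations},
Encyclopaedia Math. Sci., vol. 136, Springer, 2006; second edition, 2017.

\bibitem{jung}
H. W. E. Jung, \emph{\"Uber ganze birationale Transformationen der Ebene},
J. Reine Angew. Math. \textbf{184} (1942), 161--174.

\bibitem{kaliman02}
S. Kaliman, \emph{Polynomials with general $\mathbb{C}^2$-fibers are variables},
Pacific J. Math. \textbf{203} (2002), 161--190.

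\bibitem{kaliman04}
S. Kaliman, \emph{Free $\mathbb{C}_+$-actions on $\mathbb{C}^3$ are translations},
Invent. Math. \textbf{156} (2004), 163--173.

\bibitem{kulk}
W. van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch.
Wiskunde (3) \textbf{1} (1953), 33--41.

\bibitem{kuroda_su}
S. Kuroda, \emph{Shestakov--Umirbaev reductions and Nagata's conjecture on a
polynomial automorphism}, Tohoku Math. J. \textbf{62} (2010), 75--115.

\bibitem{kuroda_wild}
S. Kuroda, \emph{Wildness of polynomial automorphisms: applications of the
Shestakov--Umirbaev theory and its generalization}, arXiv:1110.1466.

\bibitem{lp}
S. Lamy and P. Przytycki, \emph{Presqu'un immeuble pour le groupe des
automorphismes mod\'er\'es}, Ann. H. Lebesgue \textbf{4} (2021), 605--651.

\bibitem{miyanishi}
M. Miyanishi, \emph{Normal affine subalgebras of a polynomial ring}, Algebraic and
Topological Theories, Kinokuniya, 1985, pp. 37--51.

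\bibitem{mjp}
L. Moser-Jauslin and P.-M. Poloni, \emph{Embeddings of a family of Danielewski
hypersurfaces and certain $\mathbb{C}^+$-actions on $\mathbb{C}^3$}, Ann. Inst.
Fourier \textbf{56} (2006), 1567--1581.

\bibitem{openai}
OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint
(2026), \url{https://github.com/openai/math}.

\bibitem{popov87}
V. L. Popov, \emph{On actions of $G_a$ on $\mathbb{A}^n$}, Algebraic groups
Utrecht 1986, Lecture Notes in Math., vol. 1271, Springer, 1987, pp. 237--242.

\bibitem{popov17}
V. L. Popov, \emph{Bass' triangulability problem}, Algebraic varieties and
automorphism groups, Adv. Stud. Pure Math., vol. 75, 2017, pp. 425--441.

\bibitem{rentschler}
R. Rentschler, \emph{Op\'erations du groupe additif sur le plan affine}, C. R.
Acad. Sci. Paris S\'er. A-B \textbf{267} (1968), 384--387.

\bibitem{sathaye}
A. Sathaye, \emph{Polynomial ring in two variables over a D.V.R.: a criterion},
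Invent. Math. \textbf{74} (1983), 159--168.

\bibitem{su}
I. P. Shestakov and U. U. Umirbaev, \emph{The tame and the wild automorphisms of
polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004),
197--227.

\bibitem{smith}
M. K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58}
(1989), 209--212.

\end{thebibliography}

\end{document}
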